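\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{parag}[theorem]{}
\newtheorem{example}[theorem]{Example}
\newtheorem{notations}[theorem]{Notations}

\newcommand{\bk}{\mathbf{k}}
\newcommand{\aff}{\mathbb{A}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Rational connectedness and unirationality]
{Rationally connected varieties which are not unirational,
in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Unirational variety, rationally connected variety, rational curve,
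positive characteristic, purely inseparable extension, Artin--Schreier cover.}

\begin{abstract}
Over every algebraically closed field of characteristic $p>0$, we construct a
nonsingular projective variety which is rationally connected but not unirational.
For $p\ge5$, we also construct a nonsingular projective variety which is rationally
chain connected but not rationally connected. The examples are birational to
hypersurfaces $(z_1^q-z_1)\cdots(z_r^q-z_r)=g(x^q-x,\,y^q-y)$.
\end{abstract}

\maketitle

\section{Definitions and statements of results}

In this paper $\bk$ is an algebraically closed field of characteristic $p>0$,
$q>1$ is a power of $p$, and $\wp(z)=z^q-z$. Varieties are integral.
We regard $\aff^2$ both as a group under addition and as an open subset of $\proj^2$.

\begin{definition}
Let $V$ be a variety over $\bk$.
\begin{enumerate}
\item $V$ is \emph{unirational} if some finite extension of $\bk(V)$ is purely
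transcendental over $\bk$. It is \emph{purely inseparably unirational} if this
extension of $\bk(V)$ can be chosen purely inseparable.
\item Let $V$ be projective, and let $(P_1,P_2)$ be a point of $V\times V$, generic
over $\bk$, with values in an algebraically closed extension $\Omega$ of $\bk$.
Then $V$ is \emph{rationally connected} if $P_1$ and $P_2$ lie in the image of a
morphism $\proj^1_\Omega\to V_\Omega$. It is \emph{rationally chain connected}
if they lie in a connected finite union of such images.
\end{enumerate}
\end{definition}

By spreading out, (2) agrees with the usual definitions in terms of families of curves
(\cite[IV.3]{Ko}, \cite[\S2]{RW}). One has
$$
\text{unirational}\ \Longrightarrow\ \text{rationally connected}\
\Longrightarrow\ \text{rationally chain connected}.
$$
Whether the first implication can be reversed is a long-standing question; see
\cite[Question 1.1]{BR} and the introduction of \cite{DJR}.
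The second can be reversed for nonsingular projective varieties in characteristic
zero \cite{KMM}. To our knowledge, no nonsingular projective counterexample to either
converse was known over any algebraically closed field.
We show that both converses fail in positive characteristic.

\begin{theorem}\label{main}
For every $n\ge17$, there is a nonsingular projective variety $V$ of dimension $n$ over
$\bk$ which is rationally connected and not unirational. Moreover, there is an integer
$m$ such that no rational curve in $V$ passes through $m$ general points.
\end{theorem}

\begin{theorem}\label{chain}
Suppose that $p\ge5$. For every $n\ge15$, there is a nonsingular projective variety of
dimension $n$ over $\bk$ which is rationally chain connected and not rationally connected.
\end{theorem}

Both theorems come from one construction.

\begin{definition}
Let $g\in\bk[u,v]$ have degree $d$ and let $r\ge1$. We write $C\subset\aff^2$ for the
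curve $g=0$ and $\bar C$ for its closure in $\proj^2$. We let
$X=X(g,r,q)\subset\aff^{r+2}$ be the hypersurface
\begin{equation}\label{X}
\wp(z_1)\cdots\wp(z_r)=g\big(\wp(x),\wp(y)\big),
\end{equation}
and $\pi:X\to\aff^2$ the morphism $(\wp(x),\wp(y))$.
\end{definition}

Our starting point is a theorem of Daigle \cite[1.5]{Da}: if the general fibers of
$f\in\bk[u,v]$ are rational curves, then $\bk(u,v)$ is purely inseparable over a subfield
$\bk(f,f')$. In its proof, the generic fiber is shown to become rational over the perfect
closure of the function field of the base. The same mechanism fills $X$ with unirational divisors.

\begin{proposition}\label{lines}
Let $\ell\subset\aff^2$ be a line whose point at infinity is not $\FF_q$-rational.
Suppose that $g|_\ell$ has degree $e$, with $2\le e\le r$. Then $\pi^{-1}(\ell)$ is
irreducible, of dimension $r$, and purely inseparably unirational.
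If moreover $C$ is nonsingular, then $X$ is a nonsingular variety of dimension $r+1$.
\end{proposition}

So, when $r\ge d$, two general points of $X$ lie on a common unirational divisor.
The heart of the paper is a restriction on \emph{all} rational curves of $X$,
whatever their degree.

\begin{definition}\label{adm}
\begin{enumerate}
\item An \emph{additive curve} is a translate of a closed connected one-dimensional
subgroup of $\aff^2$.
\item The polynomial $g$ is \emph{admissible} if $\bar C$ is nonsingular of degree
$d\ge14$ and
\begin{equation}\tag{$*$}
\text{if $A,B\subseteq\bk^2$ and $A+B\subseteq C$, then $|A|\le12$ or $|B|\le12$.}
\end{equation}
\end{enumerate}
\end{definition}

A general polynomial of degree $d\ge14$ is admissible (see \ref{general}).

\begin{theorem}\label{curves}
Given $p$, $d\ge14$ and $r\ge1$, there is an integer $N=N(p,d,r)$, independent of $\bk$,
with the following property. Let $g$ be admissible of degree $d$, let $q\ge N$, and let
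$\varphi:\aff^1\dashrightarrow X(g,r,q)$ be a rational map such that $\pi\circ\varphi$ is
not constant. Let $\Delta\subset\aff^2$ be the closure of the image of $\pi\circ\varphi$. Then:
\begin{enumerate}
\item[(a)] $\Delta$ is an additive curve of degree at most $N$;
\item[(b)] $\Delta\cap C$ is a union of at most $r$ translates of finite subgroups of $\bk^2$.
\end{enumerate}
\end{theorem}

The last ingredient removes any dependence on resolution of singularities in general.

\begin{theorem}\label{model}
Suppose that $d\ge3$, that $p\nmid d$, and that $\bar C$ is nonsingular and has $d$
distinct points at infinity, none of them $\FF_q$-rational.
If $r=d\pm1$, then $X(g,r,q)$ is birational to a nonsingular projective variety.
\end{theorem}

All these statements are proved in Section~\ref{proofs}.

\section*{Remarks and examples}

\noindent{\bf Scope.}
The varieties of \ref{main} are not \emph{separably} rationally connected, since that
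property gives a rational curve through any finite set of points \cite[IV.3.9]{Ko}.
We obtain no conclusion about separably rationally connected varieties, about Fano
varieties, or about characteristic zero. The proof gives no explicit value of $N$,
and we have not tried to minimize the dimensions.

\medskip
\noindent{\bf Earlier work.}
In characteristic zero, Koll\'ar proposed to disprove unirationality by showing that a
variety is not covered by rational surfaces. Beheshti--Starr \cite{BS} and
Beheshti--Riedl \cite{BR} exclude certain classes of such surfaces in Fano hypersurfaces,
and Diller--Ji--Riedl \cite{DJR} exclude rational multisections of degree two in certain
conic bundles.

In characteristic $p$, inseparable unirationality goes back to Zariski \cite{Za} and
Shioda \cite{Sh}. Cheng \cite{Che} studies it systematically for equations built from
the variables and their Frobenius powers. In the other direction, Riedl--Woolf \cite{RW}
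obstruct uniruledness by means of coniveau, and Church \cite{Chu} uses symmetric
differentials to produce simply connected supersingular surfaces which are not
unirational. For \ref{main} one needs an obstruction that still allows a rational curve
through two general points.

\medskip
\noindent{\bf The method.}
The parametrization of $\pi^{-1}(\ell)$ uses an ordering of the points of $\ell\cap C$.
These points cannot move rationally with $\ell$, because $C$ is not rational.
The proof of \ref{curves} extracts similar points of $C$ from an arbitrary rational curve.
It rests on the following observation. If $z\in\bk(t)$ and $q$ is large, then the degree
of $z$ is negligible compared with that of $z^q$, while the low order derivatives of
$z^q$ vanish. In an ultraproduct, these two properties define linearly disjoint fields,
so the two terms of $z^q-z$ can be conjugated separately.

Several ideas here have known antecedents. Separating a function from its Frobenius power
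is central to the Stepanov--Bombieri method \cite{Bo}. Nonstandard heights appear in
Robinson--Roquette \cite{RR}, and infinitely $p$-divisible elements of a saturated field
serve as constants in Hrushovski \cite{Hr}. The disjointness argument in \ref{disjoint}
is the classical one of differential algebra.

\begin{example}
Let $g$ be admissible, $r\ge d$ and $q\ge N(p,d,r)$. For general $c\in\bk$, consider
$f=\wp(x)+c\,\wp(y):X\to\aff^1$. Every fiber of $f$ is purely inseparably unirational, by
\ref{lines}. A higher-dimensional analogue of \cite[1.5]{Da} would make $\bk(X)$ purely
inseparable over a field $\bk(f,f_1,\dots,f_r)$. But \ref{curves} implies that $X$ is not
even unirational, as in the proof of \ref{main}.
\end{example}

\begin{example}
Condition $(*)$ cannot be omitted from \ref{curves}. Let $g=u^d-v^d+1$ with $p\nmid d$,
let $r=1$, and choose $c\in\bk$ with $\wp(c)=1$. Then
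$(x,y,z_1)=(t,\,t^q,\,c-\wp(t)^d)$ satisfies \eqref{X}, and $\Delta$ is the curve
$v=u^q$, of degree $q$.
\end{example}

\section{Preliminaries to the proofs}

We use twice the elementary fact that a finite subscheme of $\proj^2$ of length at most
$e+1$ imposes independent conditions on forms of degree $e$.

\begin{lemma}\label{general}
Let $d\ge14$. A general polynomial $g$ of degree $d$ is admissible.
If $p\ge5$, it also satisfies:
\begin{enumerate}
\item[(i)] $C$ contains no translate of a nontrivial finite subgroup of $\bk^2$;
\item[(ii)] no line meets $\bar C$ at a point with multiplicity greater than $3$.
\end{enumerate}
These properties are preserved by algebraically closed extensions of $\bk$.
\end{lemma}

\begin{proof}
Suppose that a family of subschemes of length $l\le d+1$ depends on fewer than $l$
parameters. By a dimension count, a general curve of degree $d$ contains no member of it.

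Suppose that $(*)$ fails. After shrinking and translating, we have $A+B\subseteq C$ with
$|A|=3$, $|B|=13$ and $0\in A$. Choose a maximal set $b_1,\dots,b_c\in B$ such that the
sets $A+b_i$ are pairwise disjoint. If $c\ge5$, then $A+\{b_1,\dots,b_5\}$ is a set of
$15$ points of $C$ depending on $4+10=14$ parameters. If $c\le4$, then
$B\subseteq\bigcup_i(b_i+A-A)$ by maximality. So $B$ is a set of $13$ points of $C$
belonging to one of finitely many families with $4+2c\le12$ parameters.
Neither case occurs for general $g$.

If $p\ge5$ and (i) fails, then $C$ contains five distinct points $a,a+b,\dots,a+4b$;
these depend on $4$ parameters. If (ii) fails, then $\bar C$ contains a subscheme of
length $4$ determined by a point and a line through it, that is, by $3$ parameters.
The last assertion follows from the Nullstellensatz.
\end{proof}

\begin{parag}\label{additive}
A connected one-dimensional algebraic subgroup of a vector group is isomorphic to the
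additive group. In particular, additive curves are rational. An additive curve has an
irreducible equation $\delta-c$, where $c$ is a constant and $\delta$ is an
\emph{additive polynomial}, that is, a linear combination of the $u^{p^i}$ and $v^{p^i}$.
Conversely, every component of a level curve of a nonzero additive polynomial is an
additive curve.
\end{parag}

\begin{lemma}\label{form}
Let $k'$ be a field containing $\FF_q$. Let $a,b\in k'^{\,n}$, and suppose that
$b_1,\dots,b_n$ are linearly independent over $\FF_q$. Then the curve
$\Gamma\subset\aff^{n+1}_{k'}$ defined by
$$
\wp(w_i)=a_i+b_it\qquad(1\le i\le n)
$$
becomes isomorphic to $\aff^1$ over a finite purely inseparable extension of $k'$.
\end{lemma}

\begin{proof}
Work first over an algebraic closure. Then $\Gamma$ is a torsor under $\FF_q^n$ over the
$t$-line. Every subgroup of index $p$ in $\FF_q^n$ is the kernel of a map
$\epsilon\mapsto\Tr_{\FF_q/\FF_p}(c\cdot\epsilon)$ with $0\ne c\in\FF_q^n$.
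The quotient of $\Gamma$ by this subgroup is the curve $w^p-w=c\cdot a+(c\cdot b)t$,
which is connected because $c\cdot b\ne0$. So the stabilizer of a component of $\Gamma$
lies in no subgroup of index $p$, and $\Gamma$ is connected. It is nonsingular and is a
translate of a subgroup of $\aff^{n+1}$, so it is an affine line.

Over the perfect closure of $k'$, the nonsingular completion of $\Gamma$ therefore has
genus $0$, and its unique point at infinity is rational. The assertion follows.
\end{proof}

\begin{notations}\label{ultra}
For $n\ge1$, let $\bk_n$ be an algebraically closed field of characteristic $p$, and let
$q_n\ge n$ be a power of $p$. Fix a nonprincipal ultrafilter on the positive integers.
Limits, and the words ``almost all $n$'', refer to this ultrafilter. Let
$K_0\subset K$ be the ultraproducts of the fields $\bk_n\subset\bk_n(t)$.
Then $K_0$ is algebraically closed. We write $(f_n)$ for a sequence representing $f\in K$.
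By \L o\'s's theorem, a first order statement holds in the pair $(K,K_0)$ if and only if
it holds in $(\bk_n(t),\bk_n)$ for almost all $n$. Fix an algebraically closed field
$\Omega$ of infinite transcendence degree over $K$.

For $f\in\bk_n(t)$, let $h(f)$ be the number of poles of $f$ on $\proj^1$, with
multiplicities. Define the Hasse derivatives $\partial_m$ by
$f(t+T)=\sum_m\partial_m(f)T^m$. They induce maps $\partial_m:K\to K$, and
$f\mapsto\sum_m\partial_m(f)T^m$ is a ring homomorphism $K\to K[[T]]$.
Given integers $\nu=(\nu_n)$, positive for almost all $n$, put
\begin{align*}
E_\nu&=\{\,f\in K\mid \lim h(f_n)/\nu_n=0\,\},\\
F&=\{\,f\in K\mid \partial_mf=0\text{ for all }m\ge1\,\}.
\end{align*}
Both are subfields of $K$ containing $K_0$.

For $z\in K$, let $z^\sharp\in K$ be the class of $(z_n^{q_n})$ and put
$\wp(z)=z^\sharp-z$. Note that $h(z_n^{q_n})=q_nh(z_n)$. Also $z^\sharp\in F$, since
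$\partial_m(z_n^{q_n})=0$ for $0<m<q_n$.
\end{notations}

\begin{lemma}\label{disjoint}
Let $E=E_\nu$ and $L=E\cap F$. Then $L$ is perfect and algebraically closed in $K$,
and the multiplication map $E\otimes_LF\to K$ is injective.
\end{lemma}

\begin{proof}
If $f^s+e_1f^{s-1}+\dots+e_s=0$ in $\bk_n(t)$, then $h(f)\le\sum h(e_i)$, by comparing
poles. So $E$ is algebraically closed in $K$. If $f\in K$ is a root of a nonzero
polynomial over $F$, then so is $\sum\partial_m(f)T^m$. A power series algebraic over $K$
is constant, so $f\in F$. Thus $F$, and hence $L$, is algebraically closed in $K$.
Elements of $L$ are killed by $\partial_1$, so they have $p$-th roots in $K$, and these
lie in $L$.

We have $h(\partial_mf)\le(m+1)h(f)$ in $\bk_n(t)$, so $\partial_mE\subseteq E$.
Suppose that $f_1,\dots,f_s\in F$ are linearly independent over $L$ but not over $E$.
Choose a nontrivial relation $\sum e_if_i=0$ over $E$ with as few terms as possible and
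with one coefficient equal to $1$. For $m\ge1$, the relation $\sum\partial_m(e_i)f_i=0$
is shorter, hence trivial. So all $e_i$ lie in $L$, a contradiction.
\end{proof}

\begin{lemma}\label{product}
Let $z_1,\dots,z_s\in K$ and suppose that $c=\prod_j\wp(z_j)$ is nonzero.
\begin{enumerate}
\item[(a)] If $c\in F$, then all $z_j$ lie in $F$.
\item[(b)] If $\nu_n=q_n\max_jh(z_{j,n})$ is positive for almost all $n$, then
$c\notin E_\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first prove the following, for any $\nu$:
\begin{equation}\label{unit}
\begin{minipage}{.85\textwidth}
if all $z_j$ lie in $E_\nu$ and $c\in E_\nu\cup F$, then each $j$ satisfies
$z_j\in F$ or $z_j^\sharp\in E_\nu$.
\end{minipage}
\end{equation}
Let $L=E_\nu\cap F$. By \ref{disjoint}, the relation $c=\prod(z_j^\sharp-z_j)$ holds in
$R=E_\nu\otimes_LF$, so each factor is a unit of $R$. If $z_j\notin F$ and
$z_j^\sharp\notin E_\nu$, then both are transcendental over $L$. In that case
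$R/(z_j^\sharp-z_j)$ maps onto the nonzero ring $E_\nu\otimes_{L(T)}F$, where $T$ is sent
to $z_j$ in $E_\nu$ and to $z_j^\sharp$ in $F$. This contradiction proves \eqref{unit}.

(a) Discard the factors with $z_j\in F$; the product remains in $F$. If some factors are
left, define $\nu$ from them as in (b). Then all $z_j$ lie in $E_\nu$. Some index $j$
attains the maximum for almost all $n$, and $z_j^\sharp\notin E_\nu$ for this index.
This contradicts \eqref{unit}.

(b) All $z_j$ lie in $E_\nu$. Suppose that $c\in E_\nu$, and discard the factors with
$z_j^\sharp\in E_\nu$. The product remains in $E_\nu$, and $\nu_n$ is unchanged for almost
all $n$. Let $e_n$ be maximal such that the remaining $z_{j,n}$ all lie in
$\bk_n(t^{p^{e_n}})$, and replace $t^{p^{e_n}}$ by $t$. This divides $\nu_n$, $h(c_n)$ and
all $h(z_{j,n})$ by the same number. So we still have $c\in E_\nu$, $z_j\in E_\nu$ and
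$z_j^\sharp\notin E_\nu$ for all $j$. But now $\partial_1z_j\ne0$ for some $j$,
contradicting \eqref{unit}.
\end{proof}

\begin{lemma}\label{points}
Let $C\subset\aff^2_{K_0}$ be a curve whose projective closure is nonsingular of degree
$d\ge3$. If the orbit of $P\in C(\Omega)$ under $\Aut(\Omega/K)$ has at most $d-2$
elements, then $P\in C(K_0)$.
\end{lemma}

\begin{proof}
The extension $K(P)/K$ is finite, of separable degree $e\le d-2$. Applying a power of
Frobenius to $P$ and to the coefficients of $C$, we may assume that it is separable.
Write $K(P)=K[T]/(\psi)$. By \L o\'s's theorem we obtain, for almost all $n$, a field
$K'_n=\bk_n(t)[T]/(\psi_n)$ of degree $e$ over $\bk_n(t)$ and a $K'_n$-point $P_n$ of a
nonsingular projective plane curve $\bar C_n$ of degree $d$ over $\bk_n$.
It suffices to show that $P_n$ is constant.

If it is not, then $\bk_n(\bar C_n)\subseteq K'_n$. The characteristic polynomial of $t$
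for this extension has a nonconstant coefficient. The polar divisor of this coefficient
is bounded by the direct image of the polar divisor of $t$, so its degree is at most $e$.
But an effective divisor of degree at most $d-2$ on $\bar C_n$ imposes independent
conditions on forms of degree $d-3$, that is, on the canonical system. By Riemann--Roch,
it is not the polar divisor of a nonconstant function.
\end{proof}

\begin{parag}\label{log}
Let $D$ be a simple normal crossing (SNC) divisor on a nonsingular variety $M$.
By the \emph{value} of a logarithmic $1$-form at a closed point $P$, we always mean its
image in the fiber of $\Omega^1_M(\log D)$ at $P$. We need the following standard facts.
\begin{enumerate}
\item Let $t_1,\dots,t_s$ be local equations of the components of $D$ through $P$, and let
$w_1,\dots,w_l$ be regular at $P$. The values of the $\dd w_i$ are linearly independent if
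and only if the $t_i$ and the $w_i-w_i(P)$ form part of a regular system of parameters.
\item Blow up a stratum of $D$ and replace $D$ by its reduced total transform.
Then the new bundle of logarithmic forms is the pullback of the old one.
\item Finitely many rational functions which are units on $M\setminus D$ can be turned into
morphisms to $\proj^1$ by a sequence of such blowings-up. This is principalization of
monomial ideals \cite{Go}.
\end{enumerate}
\end{parag}

\begin{parag}\label{toric}
We use the following case of W\l odarczyk's resolution of \'etale locally binomial
varieties (the first theorem in the introduction of \cite{Wl}), which holds in every
characteristic:
\begin{quote}\it
If a variety $V$ over $\bk$ is \'etale locally isomorphic to toric varieties, then there is
a projective birational morphism $V'\to V$ with $V'$ nonsingular.
\end{quote}
\end{parag}

\section{Proofs}\label{proofs}

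\begin{proof}[Proof of \ref{lines}]
Parametrize $\ell$ as $a+tb$, with $a,b\in\bk^2$. By hypothesis, $b_1,b_2$ are linearly
independent over $\FF_q$. Write $g(a+tb)=\kappa\prod_{j=1}^e(t-\alpha_j)$.
On $X_\ell^\circ=\pi^{-1}(\ell\setminus C)$, the functions
$\lambda_j=\wp(z_j)/(t-\alpha_j)$, $1\le j\le e$, are units, and \eqref{X} becomes
$$
\lambda_e=\frac{\kappa}{\lambda_1\cdots\lambda_{e-1}\,\wp(z_{e+1})\cdots\wp(z_r)}.
$$
Let $U\subset\aff^{r-1}$, with coordinates
$\lambda_1,\dots,\lambda_{e-1},z_{e+1},\dots,z_r$, be the open set where the denominator
is nonzero. Then $X_\ell^\circ$ is the open set $\prod(t-\alpha_j)\ne0$ in the finite
\'etale cover of $U\times\aff^1$ defined by
$$
\wp(x)=a_1+b_1t,\qquad \wp(y)=a_2+b_2t,\qquad
\wp(z_j)=\lambda_j(t-\alpha_j)\quad(1\le j\le e).
$$
Since $e\ge2$, the elements $1,\lambda_1,\dots,\lambda_e$ of $\bk(U)$ are linearly
independent over $\bk$. So $b_1,b_2,\lambda_1,\dots,\lambda_e$ are linearly independent
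over $\FF_q$. By \ref{form}, the generic fiber of the cover over $U$ becomes an affine line
over $\bk(U)^{1/p^i}$ for some $i$, and this field is purely transcendental over $\bk$.
As the cover is smooth over $U$, it follows that $X_\ell^\circ$ is integral, of dimension
$r$, and purely inseparably unirational. Every component of $\pi^{-1}(\ell)$ has dimension
at least $r$, while the fibers of $\pi$ have dimension $r-1$. So $X_\ell^\circ$ is dense in
$\pi^{-1}(\ell)$.

Now let $C$ be nonsingular. The hypersurface $Y:\ w_1\cdots w_r=g(u,v)$ is then
irreducible and nonsingular. Applying $\wp$ to each coordinate gives a finite \'etale
morphism $X\to Y$. The connected set $X_\ell^\circ$ is the full preimage of a nonempty
subset of $Y$. So $X$ is connected and nonsingular.
\end{proof}

\begin{proof}[Proof of \ref{curves}]
Suppose that no $N$ works. For each $n$, choose a counterexample to the statement with
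$N=n$. It consists of a field $\bk_n$, a power $q_n\ge n$ of $p$, an admissible polynomial
$g_n$, and a solution $(x_n,y_n,z_{1,n},\dots,z_{r,n})$ of \eqref{X} in $\bk_n(t)$, with
$x_n,y_n$ not both constant. Since the curve $g_n=0$ has positive genus, the two sides of
\eqref{X} are nonzero. Replacing $t^p$ by $t$ as often as possible, we may assume that the
$r+2$ functions do not all lie in $\bk_n(t^p)$.

With the notations of \ref{ultra}, we obtain an admissible $g\in K_0[u,v]$, its curve $C$,
and elements $x,y,z_1,\dots,z_r$ of $K$. Put $\xi=(x,y)$ and $\eta=(x^\sharp,y^\sharp)$, so that
\begin{equation}\label{eq}
g(\eta-\xi)=\prod_{j=1}^r(z_j^\sharp-z_j)\ne0.
\end{equation}
We shall prove:
\begin{equation}\label{goal}
\begin{minipage}{.85\textwidth}
$\eta-\xi$ lies on an additive curve $\Delta$, defined over $K_0$, such that
$\Delta\cap C$ is a union of at most $r$ translates of finite subgroups.
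\end{minipage}
\end{equation}
Once the degree of $\Delta$ and the orders of the subgroups are fixed, \eqref{goal} is a
first order statement. So the $n$-th solution satisfies (a) and (b) for almost all
$n\ge\deg\Delta$, which is the desired contradiction.

\smallskip\noindent
\emph{Step 1: separation of the variables.}
Put
$$
\nu_n=q_n\max\big(h(x_n),h(y_n),h(z_{1,n}),\dots,h(z_{r,n})\big),
$$
and let $E=E_\nu$, $L=E\cap F$ and $\Gcal=\Aut(\Omega/L)$. The elements $x,y,z_j$ lie in
$E$, and $x^\sharp,y^\sharp,z_j^\sharp$ lie in $F$. By \ref{disjoint}, the equality in
\eqref{eq} holds in $E\otimes_LF$. Any $\alpha,\beta\in\Gcal$ define a homomorphism
$e\otimes f\mapsto\alpha(e)\beta(f)$ from this ring to $\Omega$. Hence
\begin{equation}\label{sep}
g(\beta\eta-\alpha\xi)=\prod_{j=1}^r\big(\beta(z_j^\sharp)-\alpha(z_j)\big)
\qquad\text{for all }\alpha,\beta\in\Gcal.
\end{equation}

Neither $\xi$ nor $\eta$ lies in $L^2$. Indeed, if $\xi\in F^2$ then $g(\eta-\xi)\in F$,
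so all $z_j$ lie in $F$ by \ref{product}(a). This is impossible, because $\partial_1$ does
not kill all of $x,y,z_1,\dots,z_r$. If $\eta\in E^2$, then $g(\eta-\xi)\in E$ and the
maximum defining $\nu_n$ is attained by some $z_{j,n}$ for almost all $n$.
This contradicts \ref{product}(b).

Let $W$ and $Z$ be the subvarieties of $\aff^2_L$ with generic points $\xi$ and $\eta$.
As $L$ is perfect and algebraically closed in $K$, they are geometrically integral and of
positive dimension. From now on, points have coordinates in $\Omega$. The points of $W$
which are generic over $L$ are exactly the $\alpha\xi$, and those of $Z$ are the $\beta\eta$.

\smallskip\noindent
\emph{Step 2: constant points of $C$.}
For $1\le j\le r$, define
$$
T_j=\{\,\beta\eta-\alpha\xi\mid\alpha,\beta\in\Gcal,\ \alpha(z_j)=\beta(z_j^\sharp)\,\}.
$$
By \eqref{sep}, $T_j\subseteq C$, and every point of $C$ of the form $\beta\eta-\alpha\xi$
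belongs to some $T_j$. We claim:
\begin{equation}\label{T}
\text{$T_j\subseteq C(K_0)$, and $T_j$ is empty or a translate of a subgroup.}
\end{equation}

Let $P=\beta\eta-\alpha\xi$, where $\alpha(z_j)=\beta(z_j^\sharp)=\lambda$.
Let $\Gcal_\lambda$ be the stabilizer of $\lambda$ in $\Gcal$, and let $A$ and $B$ be the
$\Gcal_\lambda$-orbits of $\alpha\xi$ and $\beta\eta$. Then $B-A\subseteq T_j\subseteq C$.
By $(*)$, one of $A,B$ has at most $12$ elements, and $12\le d-2$.
Suppose that $|B|\le12$. The group $\Aut(\Omega/\alpha K)$ is contained in $\Gcal_\lambda$
and fixes $\alpha\xi$, so the orbit of $P$ under it has at most $12$ elements.
Applying \ref{points} to $\alpha^{-1}P$ gives $P\in C(K_0)$. If $|A|\le12$, the same
argument applies with $\beta K$ in place of $\alpha K$. Thus $T_j\subseteq C(K_0)$,
and $\Gcal$ fixes $T_j$ pointwise.

Let $P'=\beta'\eta-\alpha'\xi$ be any point of $T_j$, with
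$\alpha'(z_j)=\beta'(z_j^\sharp)$. Applying $\alpha\alpha'^{-1}$ gives
$P'=\beta''\eta-\alpha\xi$ with $\beta''(z_j^\sharp)=\lambda$, so $\alpha\xi+P'\in B$.
As $\Gcal_\lambda$ fixes $P'$, it follows that $A+P'=B$. Conversely, $A+P'=B$ implies
$P'\in B-A\subseteq T_j$. So $T_j$ is a translate of the group of translations preserving
$A$. This proves \eqref{T}. In particular:
\begin{equation}\label{const}
\begin{minipage}{.85\textwidth}
if $\zeta\in Z$ and $\omega\in W$ are each generic over $L$, and $\zeta-\omega\in C$,
then $\zeta-\omega\in C(K_0)$.
\end{minipage}
\end{equation}

\smallskip\noindent
\emph{Step 3: $Z-W$ is not dense in $\aff^2$.}
Fix a point $P\in C$ which is generic over $K$. By $(*)$, only finitely many translations
preserve $C$. So $Z-C$ and $W+C$ are dense in $\aff^2$, and each of $\eta-P$ and $\xi+P$
is a generic point of $\aff^2$ over $L$. If $W=\aff^2$, then $P=\eta-(\eta-P)$ contradicts
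\eqref{const}. If $Z=\aff^2$, then $P=(\xi+P)-\xi$ does. Hence $W$ and $Z$ are curves.

Suppose that $Z-W$ is dense. Let $\tilde Z,\tilde W$ be the nonsingular projective models
of $Z,W$ over the algebraic closure of $L$. Subtraction gives a dominant rational map
$\tilde Z\times\tilde W\dashrightarrow\proj^2$. At a point with exactly one coordinate at
infinity, this map is defined and takes its value on the line at infinity. Resolve the map
by blowing up points. Some irreducible curve on the resulting surface maps onto $\bar C$.
It is not an exceptional curve, since $\bar C$ is not rational. It does not lie over the
complement of $Z\times W$, by the preceding remark. Hence $P=\zeta-\omega$ for some
$\zeta\in Z$ and $\omega\in W$.

By \eqref{const}, one of $\zeta,\omega$ is algebraic over $L$. Suppose that $\omega$ is.
Then $Z=C+\omega$, because $P$ is generic. The set $\{\omega'\mid Z=C+\omega'\}$ is stable
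under $\Gcal$, and it has at most $12$ elements by $(*)$. So the point $\eta-\omega\in C$
has at most $12$ conjugates over $K$, and it lies in $C(K_0)$ by \ref{points}.
Then $\eta$ is algebraic over $L$, contrary to Step~1. If $\zeta$ is algebraic over $L$,
then $W=\zeta-C$, and the same argument applied to $\zeta-\xi\in C$ shows that $\xi$ is
algebraic over $L$. This is again impossible.

\smallskip\noindent
\emph{Step 4: conclusion.}
The closure $\Delta$ of $Z-W$ is therefore an irreducible curve. It is defined over $L$ and
contains $\eta-\xi$. We have $\Delta=Z-\omega$ for every $\omega\in W$. So the group of
translations preserving $\Delta$ has positive dimension, and $\Delta$ is an additive curve.
In particular $\Delta\ne C$, so $\Delta\cap C$ is a finite set of points algebraic over $L$.

If $P'\in\Delta\cap C$, then $\xi+P'$ lies on $Z$ and is not algebraic over $L$, so it
equals $\beta\eta$ for some $\beta\in\Gcal$. Hence $\Delta\cap C=T_1\cup\dots\cup T_r$.
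By \eqref{T}, this is a subset of $C(K_0)$ and a union of at most $r$ translates of finite
subgroups.

It remains to show that $\Delta$ is defined over $K_0$. Let $\delta-c$ be an equation of
$\Delta$ as in \ref{additive}, with one coefficient of $\delta$ equal to $1$.
Its divisor on $\bar C$ is supported on $\Delta\cap C$ and at infinity, hence on
$K_0$-points. So, for $\sigma\in\Aut(\Omega/K_0)$, there is $\kappa\in\Omega$ with
$\delta^\sigma-c^\sigma=\kappa(\delta-c)$ on $C$. The additive polynomial
$\delta^\sigma-\kappa\delta$ is constant on $C$, and $C$ is not an additive curve, so this
polynomial is zero. Thus $\kappa=1$, $\delta^\sigma=\delta$ and $c^\sigma=c$.
This proves \eqref{goal}, and the theorem.
\end{proof}

\begin{proof}[Proof of \ref{model}]
A general line through a point at infinity of $C$ satisfies the hypothesis of \ref{lines},
with $e=d-1$. So $X$ is a variety. We construct a projective model of $X$ to which
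\ref{toric} applies.

\smallskip\noindent
\emph{Step 1: the $(x,y)$-plane.}
Put $G=g(\wp(x),\wp(y))$. Use homogeneous coordinates with $x=x_1/x_0$ and $y=x_2/x_0$, and
let $H$ be the line $x_0=0$. Let $g^*$ be the homogenization of $g$. Define forms $\Phi$
and $\Theta$ by $\Phi^q=g^*(x_0^q,x_1^q,x_2^q)$ and
$$
g^*(x_0^q,\ x_1^q-x_0^{q-1}x_1,\ x_2^q-x_0^{q-1}x_2)=\Phi^q+x_0^{q-1}\Theta.
$$
Then
$$
G=\gamma^q(1+\rho),\qquad\text{where}\quad
\gamma=\Phi/x_0^d,\quad \rho=x_0^{q-1}\Theta/\Phi^q.
$$
Let $\Phi_1,\Phi_2$ be the partial derivatives of the binary form $\Phi|_H$. Then
$$
\Theta|_H=-x_1\Phi_1^q-x_2\Phi_2^q.
$$
The form $\Phi|_H$ has simple roots, none of them $\FF_q$-rational. Since $p\nmid d$,
Euler's identity shows that $\Phi_1,\Phi_2$ have no common root. The partial derivatives of
$\Theta|_H$ are $-\Phi_1^q$ and $-\Phi_2^q$, so $\Theta|_H$ is nonzero and has simple roots.
At a root of $\Phi|_H$, the vector $(\Phi_1,\Phi_2)$ is a nonzero multiple of $(x_2,-x_1)$.
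So $\Theta$ takes there the value of a nonzero multiple of $x_1x_2^q-x_2x_1^q$, which is not
zero. Therefore $x_0\Phi\Theta=0$ is an SNC divisor near $H$.

The residues of $\dlog\gamma$ along $x_0=0$, $\Phi=0$, $\Theta=0$ are $(-d,1,0)$.
Those of $\dlog\rho$ are $(-1,0,1)$. Consequently:
\begin{equation}\label{res}
\begin{minipage}{.85\textwidth}
at each point of $H$ the values of $\dlog\gamma$ and $\dlog\rho$ are nonzero, and they are
linearly independent if $\Phi\Theta$ vanishes at that point.
\end{minipage}
\end{equation}

Blow up nodes of the divisor over $H$ until $\rho$ is a morphism to $\proj^1$ near the
preimage of $H$. By \ref{log} and \eqref{res}, the divisor is still SNC there after we add
the curve $\rho=-1$. Next, blow up points over $\aff^2$ until the reduced preimage $D_S$ of
the curves $x_0\Phi\Theta=0$ and $G=0$ is SNC everywhere. Call the resulting surface $S$.

Let $b\in S$ lie over $H$. If $\rho(b)\ne-1$, then the bundle of logarithmic forms near $b$
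is pulled back from $\proj^2$, so \eqref{res} applies at $b$. We have
$$
\dlog G=\dlog(1+\rho)=\frac{\rho}{1+\rho}\,\dlog\rho,
$$
and if $\rho(b)=-1$ then $1+\rho$ is a local equation of a component of $D_S$.
So the value of $\dlog G$ at $b$ can be zero only if $\rho(b)=0$.

\smallskip\noindent
\emph{Step 2: a compactification of $X$.}
Give each projective $z_j$-line the boundary $\proj^1(\FF_q)$. The form
$\dlog\wp(z_j)=-\dd z_j/\wp(z_j)$ has nonzero value at every point other than $\infty$.
Write
$$
\wp(z_j)=z_j^q(1+\rho_j),\qquad\rho_j=-z_j^{1-q},\qquad\rho_0=\rho .
$$
Note that $\dlog\rho_j=\dlog z_j$ for $j\ge1$. On $S\times(\proj^1)^r$, consider
$$
\mu=\frac{z_1\cdots z_r}{\gamma},\qquad
\Psi=\frac{\wp(z_1)\cdots\wp(z_r)}{G}=\mu^q\,\frac{(1+\rho_1)\cdots(1+\rho_r)}{1+\rho_0}.
$$
The functions $\mu,\Psi,\rho_i$ are units away from the product boundary. Blow up strata to
obtain a projective SNC pair $(M,D)$ on which $\Psi$ and all ratios $\rho_i/\rho_j$ are
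morphisms to $\proj^1$. The bundle $\Omega^1_M(\log D)$ is the direct sum of the pullbacks
of the corresponding bundles on the $r+1$ factors. Let $V_0\subset M$ be the
scheme-theoretic fiber $\Psi=1$. One of its components is birational to $X$.

\smallskip\noindent
\emph{Step 3: local equations.}
Let $P\in V_0$ be a closed point, with image $b\in S$. If the value of $\dlog\Psi$ at $P$ is
nonzero, then $V_0$ is nonsingular at $P$. Assume that it is zero. By the direct sum
decomposition, $z_j(P)=\infty$ for all $j$, and $\dlog G$ has value zero at $b$.
The function $1/G=\Psi/\prod\wp(z_j)$ vanishes at $P$, so $b$ lies over $H$.
By Step~1, $\rho(b)=0$.

Thus all $\rho_i$ vanish at $P$. It follows that $\mu$ is regular at $P$ and $\mu(P)=1$.
With $\tau=\mu-1$, the equation of $V_0$ near $P$ is
$$
\tau^q=\theta,\qquad\text{where}\quad
\theta=\frac{1+\rho_0}{(1+\rho_1)\cdots(1+\rho_r)}-1.
$$
Let $t_1,\dots,t_s$ be local equations of the components of $D$ through $P$.
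The ideal $(\rho_0,\dots,\rho_r)$ is generated by a monomial $m$ in the $t_i$.
So $\theta=mw$ with $w$ regular at $P$, and the constants $c_i=(\rho_i/m)(P)$ are not all
zero. Consider the logarithmic form $\omega=\dd\theta/m=\dd w+w\dlog m$.
The values at $P$ satisfy
$$
\omega=c_0\dlog\rho-\sum_{j=1}^rc_j\dlog z_j,\qquad
\dd\tau=-\dlog\gamma+\sum_{j=1}^r\dlog z_j\ne0.
$$

We claim that these two values are linearly independent. Suppose that
$\omega=\lambda\,\dd\tau$ at $P$. Then $c_j=-\lambda$ for all $j\ge1$, and
$c_0\dlog\rho=-\lambda\dlog\gamma$ at $b$. By \eqref{res}, all $c_i$ are nonzero and $b$
lies over a point of $H$ where $\Phi\Theta\ne0$. Let $\sigma$ be a local equation of $H$ at
that point. Up to units at $P$, every $\rho_i$ then equals $\sigma^{q-1}$. So, up to units,
$z_j=\sigma^{-1}$, $\gamma=\sigma^{-d}$ and $\mu=\sigma^{d-r}$.
This is absurd, because $\mu$ is a unit and $r\ne d$. The claim follows.

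Suppose that $w(P)=0$, or that all exponents of $m$ are divisible by $p$. Then $\omega$ and
$\dd w$ have the same value at $P$. By \ref{log}(1), the functions $t_1,\dots,t_s,\tau,w$
belong to a system of \'etale coordinates at $P$, and $V_0$ is given by $\tau^q=mw$.
In the remaining case, $w$ is a unit and some $t_i$ has an exponent $e$ in $m$ which is
prime to $p$. Replacing $t_i$ by $t_iw^{1/e}$ on an \'etale neighborhood, we get the
equation $\tau^q=m$, where $t_1,\dots,t_s,\tau$ belong to a system of \'etale coordinates.

In both cases, the equation sets $\tau^q$ equal to a monomial in the other coordinates with
an exponent prime to $p$. Such a hypersurface is integral, and its normalization is toric.
So $V_0$ is reduced and its normalization is \'etale locally toric.
Applying \ref{toric} to the component birational to $X$ completes the proof.
\end{proof}

In the two remaining proofs we use the following remark. Let $V'$ be a unirational variety
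over an algebraically closed field $k'$, and let $(P,P')$ be a geometric generic point of
$V'\times_{k'}V'$. Then $P$ and $P'$ lie on a rational curve in $V'$. Indeed, they lift to
two points in the domain of a unirational parametrization, and these can be joined by a line.

\begin{proof}[Proof of \ref{main}]
Choose $d\in\{14,15\}$ prime to $p$, and put $r=d+1$. Choose $q\ge N=N(p,d,r)$, and then a
general $g$ of degree $d$. It is admissible by \ref{general}, and it satisfies the
hypotheses of \ref{model}. So $X$ has a nonsingular projective model $V$, of dimension
$r+1\le17$. We identify a dense open subset of $V$ with one of $X$.

Let $(P_1,P_2)$ be generic in $X\times X$, and let $\ell$ be the line through $\pi(P_1)$
and $\pi(P_2)$. It is a generic line, defined over an algebraically closed field $k'$ of
transcendence degree $2$ over $\bk$. By \ref{lines}, $\pi^{-1}(\ell)$ is unirational of
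dimension $r$ over $k'$. The pair $(P_1,P_2)$ has transcendence degree $2(r+1)-2=2r$ over
$k'$, so it is generic in $\pi^{-1}(\ell)\times\pi^{-1}(\ell)$.
By the remark, $V$ is rationally connected.

Let $m=\binom{N+2}{2}$. The images under $\pi$ of $m$ general points of $X$ lie on no plane
curve of degree at most $N$. By \ref{curves}(a), no rational curve passes through these $m$
points. On a unirational variety, however, $m$ general points lift to an affine space and
can be joined there by a polynomial curve. So $V$ is not unirational.

The product of $V$ with a projective space has the same properties, and this gives every
dimension $n\ge17$.
\end{proof}

\begin{proof}[Proof of \ref{chain}]
Choose $d\in\{14,15\}$ prime to $p$, and put $r=d-1$. Choose $q\ge N(p,d,r)$, and then a
general $g$ of degree $d$. By \ref{model}, $X$ has a nonsingular projective model $V$, of
dimension $d\le15$. As above, products with projective spaces give the higher dimensions.
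Let $(P_1,P_2)$ be generic in $X\times X$.

Fix two distinct points at infinity $O_1,O_2$ of $C$, and let $\ell_i$ be the line through
$O_i$ and $\pi(P_i)$. It is defined over an algebraically closed field $k_i$ of
transcendence degree $1$ over $\bk$, and $g|_{\ell_i}$ has degree $d-1=r$.
So $\pi^{-1}(\ell_i)$ is unirational over $k_i$, by \ref{lines}.
Let $P_3$ be a point of a component of $\pi^{-1}(\ell_1\cap\ell_2)$, generic over
$\bk(P_1,P_2)$. The pair $(P_i,P_3)$ has transcendence degree $(r+1)+1+(r-1)$ over $\bk$,
hence $2r$ over $k_i$. By the remark, $P_i$ and $P_3$ lie on a rational curve.
Thus $V$ is rationally chain connected.

Suppose that $P_1$ and $P_2$ lie on a single rational curve. Apply \ref{curves} over an
algebraically closed field of definition of that curve. We obtain an additive curve
$\Delta$ through $\pi(P_1)$ and $\pi(P_2)$. By \ref{curves}(b) and \ref{general}(i),
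\begin{equation}\label{few}
|\Delta\cap C|\le d-1.
\end{equation}
A generic line meets $C$ in $d$ points, so $\Delta$ is not a line.
Let $\delta-c$ be its equation, as in \ref{additive}. Then $\deg\delta=p^e\ge5$, and the
leading form of $\delta$ is a power of a linear form. So $\delta$ has a pole of order $p^e$
at each of at least $d-1$ points at infinity of $C$. Hence $\delta-c$ has at least $5(d-1)$
zeros on $\bar C$, counted with multiplicity, and at most one point at infinity is among them.

The linear part $\delta_1$ of $\delta$ is nonzero, because $\delta-c$ is not a $p$-th
power. We have $\dd\delta=\dd\delta_1$. By \ref{general}(ii), and because $p>3$, the form
$\dd\delta_1$ vanishes to order at most $2$ at every point of $\bar C$. So each zero of
$\delta-c$ has multiplicity at most $3$. Therefore
$$
|\Delta\cap C|\ge\tfrac53(d-1)-1>d-1,
$$
contrary to \eqref{few}. So $V$ is not rationally connected.
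\end{proof}

\end{document}
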